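\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Hom}{\mathrm{H}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Converses to the Garland method]{Converses to the Garland method\\ for buildings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Garland method a group acting geometrically on a locally finite building has property (T) if a cosine matrix built from the spectral gaps of the rank two links is positive definite. We show that this condition is equivalent to property (T) for all residue stabilizers, and that it is equivalent to property (T) for the group itself in rank three, in hyperbolic type, in even type and in further cases. This yields exact thresholds for Kac--Moody groups and, for hyperbolic simplex buildings, a dichotomy between property (T) and the Haagerup property. The main tool is a local to global theorem for the index of a Hermitian form. It also extends the unitarity theorem of Barbasch and Moy to all locally finite buildings, with a short geometric proof.
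\end{abstract}

\maketitle

\section{Introduction}

Garland \cite{Gar} deduced the vanishing of cohomology for lattices acting on affine buildings from spectral gaps of links. Babson and Welker \cite{BW} distilled his argument into an inequality which forces a three term complex to be exact, and observed for a triangulated torus that the conclusion can fail once the inequality becomes an equality. One would like to know whether such spectral hypotheses mark the true boundary of vanishing. For random groups they do not: the link criterion gives property (T) above density $\frac13$ \cite{Z}, while the threshold is $\frac14$ \cite{As,Op2}.

For buildings the method was developed in \cite{BS,DJ,EJ,K,GO}. In degree one it gives property (T) whenever a certain cosine matrix $C$ is positive definite. This covers the thick irreducible affine buildings of dimension at least two \cite{Op1}, but in other types it requires large thickness. Some small triangles of groups without property (T) were found by computer in \cite{CCKW}. We know of no earlier general result on $2$-spherical buildings for which the condition on $C$ fails.

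In this note we show that for buildings the spectral hypothesis is the true boundary, in the following senses.
\begin{itemize}
\item In every type, $C$ is positive definite if and only if all residue stabilizers have property (T). If $C$ has at most one negative eigenvalue, or if no label of the diagram is odd, then $C$ is positive definite if and only if the group itself has property (T) (Theorem~\ref{thm:main}). The first case includes all types of rank three and all hyperbolic types.
\item For thick buildings whose proper residues are finite, the only alternative to property (T) is the Haagerup property (Theorem~\ref{thm:haagerup}).
\item The Kac--Moody group over $\FF_q$ whose diagram is the complete graph on $n\geq4$ vertices has property (T) if and only if $q\geq n^2-2n-1$ (Corollary~\ref{cor:km}).
\item In every type and every degree, the vanishing of cohomology with all unitary coefficients depends only on the Coxeter group and the sizes of the panels (Corollary~\ref{cor:coh}).
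\end{itemize}
We do not prove that property (T) for the group alone forces $C$ to be positive definite in every type. This is Conjecture~\ref{conj}.

All four statements rest on Theorem~\ref{thm:index}, which computes the index of a Hermitian form on a building from its finite residues. It also shows that every unitary module of the Iwahori--Hecke algebra comes from a unitary representation of the group (Theorem~\ref{thm:bm}). For split $p$-adic groups this is a theorem of Barbasch and Moy \cite{BM1,BM2}, extended by Ciubotaru \cite{Ci}. Their proofs use the theory of tempered representations and signature characters.

Several ingredients are borrowed. For Coxeter groups the forms we use were studied by Bo\.zejko and Speicher \cite{BoS}. Projections along geodesics in affine buildings are used in a related way in \cite{MS,BeS}. The reflection module is due to Kilmoyer (see \cite{CIK}), and actions of automorphism groups of trees on infinite dimensional hyperbolic space were constructed in \cite{BIM}.

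The index theorem is in \S\ref{sec:2} and Hecke modules are treated in \S\ref{sec:3}. The consequences for groups are drawn in \S\ref{sec:4}. Longer proofs are collected in \S\ref{sec:5}, and \S\ref{sec:6} works out triangle buildings and Kac--Moody groups.

\section{Braided Structures}\label{sec:2}

Let $(W,S)$ be a Coxeter system with $S$ finite, labels $m_{st}$ and length function $\ell$. Let $\Delta$ be a building of type $(W,S)$, viewed as a set of chambers with a Weyl distance $\delta$ (see \cite{AB}). We assume that every $s$-panel has $q_s+1<\infty$ chambers. Then $q_s=q_t$ if $m_{st}$ is odd. The building is {\sf thick} if all $q_s\geq2$. Automorphisms are required to preserve $\delta$.

A subset $J\subseteq S$, or a residue of type $J$, is {\sf spherical} if $W_J$ is finite. Spherical residues are finite. For a residue $R$ and a chamber $c$ the {\sf gate} $g=\pr_R(c)$ is the chamber of $R$ with
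\begin{equation}\label{eq:gate}
\delta(c,d)=\delta(c,g)\,\delta(g,d)\quad\text{for all } d\in R,
\end{equation}
where the lengths of the two factors add.

Hermitian forms are linear in the first variable and may be indefinite or degenerate. Write $\nu(U)$ for the supremum of the dimensions of the negative definite subspaces of $U$. This index is additive on orthogonal direct sums.

\begin{defn}
A {\sf braided structure} is a complex vector space $V$ with a Hermitian form $\la\,,\ra$ and self-adjoint operators $X_s$, $s\in S$, which satisfy the braid relations of $W$.
\end{defn}

The product $X_w$ of the $X_s$ along a reduced word for $w$ depends only on $w$, and its adjoint is $X_{w^{-1}}$. For $Y\subseteq\Delta$ let $F_Y=\bigoplus_{c\in Y}V$ be the algebraic direct sum, and write $c\otimes v$ for the vector $v$ in the summand of $c$. Then
$$[\,c\otimes v,\ d\otimes u\,]=\la v,\,X_{\delta(c,d)}u\ra$$
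defines a Hermitian form on $F_\Delta$ which is invariant under $\Aut(\Delta)$. Each summand is isometric to $V$.

The only geometric input is the next lemma, which is proved in \S\ref{sec:5}.

\begin{lem}\label{lem:exhaust}
There is a sequence $R_1,R_2,\dots$ of spherical residues covering $\Delta$ such that the sets $Y_k=R_1\cup\dots\cup R_k$ satisfy $\pr_{R_{k+1}}(Y_k)\subseteq Y_k$.
\end{lem}

\begin{thm}\label{thm:index}
Let $V$ be a braided structure with $\nu(V)<\infty$. If $\nu(F_R)=\nu(V)$ for every spherical residue $R$, then $\nu(F_\Delta)=\nu(V)$.
\end{thm}

\begin{proof}
For a residue $R$ define a linear map $p_R:F_\Delta\to F_R$ by
$$p_R(c\otimes v)=g\otimes X_{\delta(g,c)}v,\qquad g=\pr_R(c).$$
It is the identity on $F_R$. For $d\in R$ we get from \eqref{eq:gate} that
$$[c\otimes v,d\otimes u]=\la v,X_{\delta(c,g)}X_{\delta(g,d)}u\ra=[\,p_R(c\otimes v),d\otimes u\,].$$
Hence $\ker p_R$ is orthogonal to $F_R$.

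We show by induction that $\nu(F_{Y_k})=\nu(V)$, which suffices. For $k=1$ this is assumed. Put $Y=Y_k$, $R=R_{k+1}$ and $N=F_Y\cap\ker p_R$. By Lemma~\ref{lem:exhaust} the set $Y\cap R$ is nonempty and $p_R(F_Y)=F_{Y\cap R}$. So there are orthogonal decompositions
$$F_Y=N\oplus F_{Y\cap R}\qquad\text{and}\qquad F_{Y\cup R}=N\oplus F_R .$$
Since $\nu(F_{Y\cap R})\geq\nu(V)=\nu(F_Y)$, the first gives $\nu(N)=0$. The second then gives $\nu(F_{Y\cup R})=\nu(F_R)=\nu(V)$.
\end{proof}

\section{Hecke Modules}\label{sec:3}

We now describe the braided structures to which Theorem~\ref{thm:index} will be applied. Proofs not given here are in \S\ref{sec:5}.

\begin{defn}
A {\sf Hecke module} is a braided structure in which
$$X_s=1-(1+q_s^{-1})\,Q_s$$
for self-adjoint idempotents $Q_s$. It is {\sf unitary} if $V$ is a Hilbert space. Its {\sf Laplacian} is $L=\sum_{s\in S}Q_s$.
\end{defn}

Equivalently, the operators $T_s=q_sX_s$ are self-adjoint and define a module over the Iwahori--Hecke algebra with parameters $(q_s)$. In particular
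\begin{equation}\label{eq:hecke}
X_sX_w=\begin{cases}X_{sw}&\text{if }\ell(sw)>\ell(w),\\ q_s^{-1}X_{sw}+(1-q_s^{-1})X_w&\text{otherwise.}\end{cases}
\end{equation}
Write $q_w$ for the product of the $q_s$ along a reduced word for $w$. It is the number of chambers at Weyl distance $w$ from a given one.

\begin{lem}\label{lem:finite}
If $R$ is a spherical residue of type $J$ and $V$ is a unitary Hecke module for $(W_J,J)$, then $\nu(F_R)=0$.
\end{lem}

Together with Theorem~\ref{thm:index} this gives the extension of the Barbasch--Moy theorem.

\begin{thm}\label{thm:bm}
For every unitary Hecke module $V$ there are a continuous unitary representation $(\pi,M)$ of $\Aut(\Delta)$ and linear isometries $\iota_c:V\to M$, $c\in\Delta$, whose images span a dense subspace, such that
$$\pi(g)\,\iota_c=\iota_{gc}\qquad\text{and}\qquad\sum_{d\,:\,\delta(c,d)=w}\iota_d=q_w\,\iota_cX_w .$$
If a closed subgroup $G$ is transitive on the pairs of chambers at each Weyl distance, then $\iota_c(V)$ is the space of $G_c$-fixed vectors of $M$.
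\end{thm}

For $s\neq t$ put $\lambda_{st}=0$ if $m_{st}=2$ and $\lambda_{st}=1$ if $m_{st}=\infty$. Otherwise define $\lambda_{st}>0$ by
\begin{equation}\label{eq:lambda}
\lambda_{st}^2=\frac{q_s+q_t+2\sqrt{q_sq_t}\,\cos(2\pi/m_{st})}{(q_s+1)(q_t+1)} .
\end{equation}
For finite $m_{st}$ the number $1-\lambda_{st}$ is the spectral gap of the link graph of type $\{s,t\}$, that is, of the incidence graph of a generalized $m_{st}$-gon.

\begin{defn}
The {\sf cosine matrix} $C$ of $\Delta$ has entries $C_{ss}=1$ and $C_{st}=-\lambda_{st}$. Its principal submatrix on $J\subseteq S$ is $C_J$. A {\sf twist} of $C_J$ is a Hermitian matrix with ones on the diagonal whose entries have the same absolute values as those of $C_J$.
\end{defn}

\begin{lem}\label{lem:two}
Let $s\neq t$ and $m_{st}<\infty$, and consider Hecke modules for $W_{\{s,t\}}$.
\begin{itemize}
\item[(i)] Any two orthogonal projections $Q_s,Q_t$ of rank one on $\CC^2$ with $\tr(Q_sQ_t)=\lambda_{st}^2$ define a unitary module.
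\item[(ii)] An irreducible unitary module has dimension one or two. In the latter case $Q_s,Q_t$ have rank one and $\tr(Q_sQ_t)\leq\lambda_{st}^2$.
\item[(iii)] $\lambda_{st}\leq\cos(\pi/m_{st})$.
\end{itemize}
\end{lem}

The Garland method now takes the following known form (compare \cite{K,GO}).

\begin{prop}\label{prop:garland}
If $\mu$ is the least eigenvalue of $C$, then $L^2\geq\mu L$ in every unitary Hecke module.
\end{prop}

\begin{proof}
For $s\neq t$ we have $\mathrm{Re}\la Q_sv,Q_tv\ra\geq-\lambda_{st}\|Q_sv\|\|Q_tv\|$. This is trivial if $m_{st}=\infty$. Otherwise it holds in each irreducible module for $W_{\{s,t\}}$ by Lemma~\ref{lem:two}(ii), and it passes to orthogonal sums by the Cauchy--Schwarz inequality. Therefore
$$\|Lv\|^2\geq\sum_{s,t}C_{st}\|Q_sv\|\|Q_tv\|\geq\mu\sum_s\|Q_sv\|^2=\mu\la Lv,v\ra.\qedhere$$
\end{proof}

In the other direction, a failure of positive definiteness produces a module of Lorentzian signature.

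\begin{prop}\label{prop:lorentz}
Let $J\subseteq S$ be such that $m_{st}$ is even or infinite whenever $s\in J$ and $t\notin J$. Suppose that $C_J$ is not positive definite and that some twist of $C_J$ has at most one negative eigenvalue, counted with multiplicity. Then there are a Hecke module $V$ and a vector $\eta\in V$ with
$$\nu(F_\Delta)=1,\qquad\la\eta,\eta\ra=-1,\qquad\sup_{w\in W}|\la\eta,X_w\eta\ra|=\infty .$$
\end{prop}

\begin{proof}[Sketch of proof (see \S\ref{sec:5} for the full proof)]
Use a twist of $C_J$ as the Gram matrix of vectors $e_s$ and let $Q_s$ be the projection to $e_s$. A spherical parabolic subgroup acts trivially on the complement of a positive definite subspace. So Lemma~\ref{lem:finite} verifies the hypothesis of Theorem~\ref{thm:index}.
\end{proof}

\section{Application to Cohomology and Property (T)}\label{sec:4}

Say that $G$ acts {\sf geometrically} on $\Delta$ if $G$ is a second countable, totally disconnected, unimodular locally compact group acting by automorphisms, with compact open chamber stabilizers and finitely many orbits of chambers. Examples are cocompact lattices in $\Aut(\Delta)$ and complete Kac--Moody groups over finite fields. The stabilizer of a residue $R$ is open in $G$ and acts geometrically on $R$.

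For a unitary representation $(\pi,M)$ of such a group let $V_\pi$ be the Hilbert space of equivariant maps $f:\Delta\to M$, with
$$\|f\|^2=\sum_{c\in G\backslash\Delta}\frac{\|f(c)\|^2}{\mathrm{vol}(G_c)},\qquad (X_sf)(c)=\frac1{q_s}\sum_{d\,:\,\delta(c,d)=s}f(d).$$
The $X_s$ satisfy the Hecke relations by the building axioms, and they are self-adjoint because $G$ is unimodular. So $V_\pi$ is a unitary Hecke module, in which $1-Q_s$ averages over $s$-panels.

\subsection{Cohomology}

For a Hecke module $V$ put $V^J=\bigcap_{s\in J}\ker Q_s$. Let $\mathcal{C}(V)$ be the cochain complex with
$$\mathcal{C}^k(V)=\bigoplus_{J_0\subsetneq\dots\subsetneq J_k\ \text{spherical}}V^{J_0},$$
whose differential is the alternating sum over the omission of one $J_i$.

\begin{cor}\label{cor:coh}
Let $G$ act geometrically on $\Delta$ and let $k\geq0$. The continuous cohomology $\Hom^k(G,\pi)$ vanishes for all unitary representations $\pi$ if and only if $\mathcal{C}(V)$ is exact in degree $k$ for all unitary Hecke modules $V$. In particular this condition depends only on $(W,S)$ and $(q_s)$, and so does property (T) for $G$.
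\end{cor}

\begin{proof}
The Davis realization of $\Delta$ is the order complex of the poset of spherical residues. It is contractible and $G$ acts properly on it, so $\Hom^*(G,\pi)$ is computed by its equivariant cochains (see \cite[Chapter X]{BoW} and \cite{DJ}). A chain of residues is determined by its smallest member and its types. Hence these cochains form the complex $\mathcal{C}(V_\pi)$, which gives one implication.

Conversely, given $V$ take $\pi$ from Theorem~\ref{thm:bm}. The map $v\mapsto(c\mapsto\iota_cv)$ is a multiple of an isometry $V\to V_\pi$ and commutes with the $X_s$. So $V$ is a direct summand of $V_\pi$, and $\mathcal{C}(V)$ is a direct summand of $\mathcal{C}(V_\pi)$. Finally, property (T) is the case $k=1$ by the Delorme--Guichardet theorem \cite[\S2.12]{BHV}.
\end{proof}

\subsection{Property (T)}

A real symmetric kernel $\psi$ with zero diagonal is of {\sf negative type} if $\sum t_ct_d\psi(c,d)\leq0$ for all finitely supported real $t$ with $\sum t_c=0$. In that case $\sqrt\psi$ is a pseudometric.

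\begin{prop}\label{prop:kernel}
In the situation of Proposition~\ref{prop:lorentz} the kernel
$$\psi(c,d)=\log|\la\eta,X_{\delta(c,d)}\eta\ra|$$
on $\Delta$ is unbounded and of negative type. No locally compact group which acts on $\Delta$ by automorphisms, with open chamber stabilizers and finitely many orbits of chambers, has property (T).
\end{prop}

\begin{thm}\label{thm:main}
Let $G$ act geometrically on $\Delta$.
\begin{itemize}
\item[(i)] The matrix $C$ is positive definite if and only if the stabilizer in $G$ of every residue, including $\Delta$, has property (T).
\item[(ii)] Suppose that some twist of $C$ has at most one negative eigenvalue, or that no $m_{st}$ with $s\neq t$ is odd. Then $G$ has property (T) if and only if $C$ is positive definite.
\end{itemize}
\end{thm}

\begin{proof}
Let $C$ be positive definite and let $\pi$ have no nonzero invariant vector. If $Lf=0$ in $V_\pi$, then $f$ is constant on panels, hence constant, hence zero. So $L\geq\mu>0$ on $V_\pi$ by Proposition~\ref{prop:garland}.

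Let $c_1,\dots,c_r$ represent the orbits of chambers. For a unit vector $\xi$ define $f\in V_\pi$ by letting $f(c_i)$ be the average of $\xi$ over $G_{c_i}$. If $\xi$ is almost invariant under a suitable compact set, then $f$ is close to $\xi$ on the finitely many chambers equal or adjacent to some $c_i$. Then $\|Lf\|/\|f\|$ is small, which is impossible. Thus $G$ has property (T). The same argument applies to every residue, since each $C_J$ is positive definite.

Now assume that $C$ is not positive definite, and choose $J$ minimal such that $C_J$ is not. By interlacing, $C_J$ has at most one negative eigenvalue. Proposition~\ref{prop:kernel}, applied to a residue of type $J$ as a building in its own right, completes the proof of (i). For (ii) apply it to $\Delta$, using the subset $S$ in the first case and the subset $J$ in the second.
\end{proof}

The first hypothesis of (ii) holds if for some $s$ all components of $S-\{s\}$ are spherical or affine. Indeed $C_{S-\{s\}}$ is then positive semidefinite by Lemma~\ref{lem:two}(iii), and interlacing applies. This covers all types of rank three and all hyperbolic types, compact or not.

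\begin{thm}\label{thm:haagerup}
Let $\Delta$ be thick, let every proper subset of $S$ be spherical, and let $G$ act geometrically on $\Delta$. If $C$ is positive definite, then $G$ has property (T). Otherwise $G$ has the Haagerup property. If $\det C<0$, then moreover $\Delta$ admits an $\Aut(\Delta)$-equivariant quasi-isometric embedding into a real hyperbolic space, possibly of infinite dimension.
\end{thm}

\section{Proofs}\label{sec:5}

\begin{proof}[Proof of Lemma~\ref{lem:exhaust}]
We use the following facts on the Davis realization $|\Delta|$ (see \cite[Chapters 12 and 18]{D}). It is a CAT(0) space covered by compact sets $K_c$, one for each chamber, and a bounded set meets only finitely many of them. For every point $z$ the set $R(z)=\{c\,|\,z\in K_c\}$ is a spherical residue. Apartments are convex copies of the Davis complex of $W$. In that complex the wall of $s\in S$ bounds a closed convex halfspace $H_s$ containing the fundamental chamber $K$. One has $K=\bigcap_{s\in S}H_s$, and $wK\subseteq H_s$ if $\ell(sw)>\ell(w)$.

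\smallskip
\noindent{\sf Claim:} Let $z\neq u$ be points, $d\in R(u)$ and $g=\pr_{R(z)}(d)$. Then $K_g$ contains an initial segment of the geodesic from $z$ to $u$.

\smallskip
Choose an apartment containing $g$ and $d$. It contains the geodesic. Identify it with the Davis complex so that $K_g=K$ and $K_d=wK$. The type of $R(z)$ is the set $J$ of those $s$ whose wall contains $z$. If $s\in J$, then $\ell(sw)>\ell(w)$ because $g$ is the gate. So $H_s$ contains $z$ and $u$, and hence the whole geodesic. If $s\notin J$, then $z$ is an interior point of $H_s$. The claim follows from $K=\bigcap H_s$.

\smallskip
Fix a point $x_0$. List the chambers as $c_1,c_2,\dots$ so that the distances $r_k$ from $x_0$ to $K_{c_k}$ are nondecreasing. Choose $z_k\in K_{c_k}$ at distance $r_k$ from $x_0$ and put $R_k=R(z_k)$. Since $c_k\in R_k$, these residues cover $\Delta$.

Let $d\in R_i$ with $i\leq k$, and let $g=\pr_{R_{k+1}}(d)$. If $z_i=z_{k+1}$, then $g=d\in Y_k$. Otherwise the CAT(0) inequality shows that all interior points of the geodesic from $z_{k+1}$ to $z_i$ are at distance less than $r_{k+1}$ from $x_0$. By the claim $K_g$ contains such a point. Hence $g=c_j$ for some $j\leq k$, and so $g\in Y_k$.
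\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:finite}]
For $w\in W_J$ let $T_w^R$ be the $R\times R$ matrix with entry $1$ at $(c,d)$ if $\delta(c,d)=w$ and entry $0$ otherwise. These matrices are a basis of a unital $*$-subalgebra $\mathcal{A}$ of the full matrix algebra, isomorphic to the Hecke algebra of $W_J$. The assignment $T^R_w\mapsto q_wX_w$ is a $*$-representation of $\mathcal{A}$ on $V$.

Let $\mathbb{E}$ be the orthogonal projection onto $\mathcal{A}$ for the trace inner product. It is a conditional expectation and therefore completely positive. The $T_w^R$ are orthogonal and have squared norm $|R|q_w$. So the matrix units $E_{cd}$ satisfy
$$\mathbb{E}(E_{cd})=\frac{T^R_{\delta(c,d)}}{|R|\,q_{\delta(c,d)}} .$$
The block matrix $(E_{cd})_{c,d\in R}$ is a positive multiple of an orthogonal projection. Applying first $\mathbb{E}$ and then the representation shows that $(X_{\delta(c,d)})_{c,d\in R}$ is a positive operator on $\bigoplus_RV$. Its quadratic form is the form of $F_R$.
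\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bm}]
By Lemma~\ref{lem:finite} and Theorem~\ref{thm:index} the form on $F_\Delta$ is positive semidefinite. Let $M$ be the completion of the quotient by the radical, and let $\iota_cv$ be the class of $c\otimes v$. The group $\Aut(\Delta)$ acts unitarily by permuting the summands. The action is continuous because vectors in $F_\Delta$ have open stabilizers.

Let $\delta(c,e)=w$ and consider the $q_s$ chambers $d$ with $\delta(c,d)=s$. If $\ell(sw)>\ell(w)$, all of them have $\delta(d,e)=sw$. Otherwise one has $\delta(d,e)=sw$ and the others have $\delta(d,e)=w$. By \eqref{eq:hecke}, in both cases
$$\sum_d X_{\delta(d,e)}=q_sX_sX_w .$$
Hence $\sum_dd\otimes v$ and $c\otimes q_sX_sv$ have the same inner product with every $e\otimes u$. This proves the summation formula for generators, and induction on the length gives it in general.

For $G$ as in the last assertion and $\delta(c,d)=w$, the formula shows that the average of $\iota_dv$ over $G_c$ is $\iota_cX_wv$. So the orthogonal projection to the $G_c$-fixed vectors has image $\iota_c(V)$.
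\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Put $m=m_{st}$. By \cite[Theorem 8.3.1]{GP} the irreducible modules of the dihedral Hecke algebra have dimension at most two. Those of dimension two are indexed by the integers $1\leq j<m/2$. In the module with index $j$ the idempotents $Q_s,Q_t$ have rank one, and $\tr(Q_sQ_t)$ is the right side of \eqref{eq:lambda} with $2\pi j/m$ in place of $2\pi/m$. This gives (ii).

For (iii) we may assume $m\geq3$. Write $q_s=e^{2a}$ and $q_t=e^{2b}$ with $a,b\geq0$. Then
$$\lambda_{st}^2=\frac{\cosh(a-b)+\cos(2\pi/m)}{2\cosh a\cosh b} .$$
If $m\geq4$, this is at most $\frac12(1+\cos\frac{2\pi}m)=\cos^2\frac\pi m$, because $\cosh(a-b)\leq\cosh a\cosh b$ and $\cos\frac{2\pi}m\geq0$. If $m=3$, then $a=b$ and it is at most $\frac14$.

Two idempotents of rank one on $\CC^2$ are determined up to simultaneous conjugation by the trace of their product, provided that it is not $0$ or $1$. So for $m\geq3$ the pair in (i) is the module with $j=1$. For $m=2$ the two projections are orthogonal and commute.
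\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lorentz}]
We first find a twist $C'$ of $C_J$ which has at most one negative eigenvalue and is not positive definite. If the given twist is not positive definite, we take it. Otherwise we join it to $C_J$ by a path of twists and take the first matrix on the path which is not positive definite. That matrix is positive semidefinite.

\smallskip
\noindent{\sf The space.} Let $V_0$ have basis $(e_s)_{s\in J}$ and form $\la e_s,e_t\ra=C'_{st}$. The operator $L_0v=\sum_{s\in J}\la v,e_s\ra e_s$ on $V_0$ has the same eigenvalues as $C'$. If $v=\sum v_se_s$ and $L_0v=\kappa v$, then $\la v,v\ra=\kappa\sum|v_s|^2$. There are two cases.
\begin{itemize}
\item[(A)] $C'$ has a negative eigenvalue $-\kappa$. Put $V=V_0$ and choose $\eta$ with $L_0\eta=-\kappa\eta$ and $\la\eta,\eta\ra=-1$.
\item[(B)] $C'$ is positive semidefinite. Choose $z=\sum z_se_s\neq0$ with $L_0z=0$. Put $V=V_0\oplus\CC\eta$, with $\la\eta,\eta\ra=-1$ and $\la\eta,e_s\ra=-z_s$.
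\end{itemize}
In both cases $\nu(V)=1$. Define self-adjoint idempotents by $Q_sv=\la v,e_s\ra e_s$ for $s\in J$ and $Q_s=0$ for $s\notin J$.

\smallskip
\noindent{\sf The module.} Let $I\subseteq S$ be spherical and let $U$ be the span of the $e_s$ with $s\in I\cap J$. For $x=\sum x_se_s\in U-\{0\}$, Lemma~\ref{lem:two}(iii) gives
$$\la x,x\ra\geq\sum_s|x_s|^2-\sum_{s\neq t}\cos(\pi/m_{st})\,|x_s||x_t|>0,$$
since the form of a finite Coxeter group is positive definite. Hence $V=U\oplus U^\perp$. For $s\in I$ the operator $Q_s$ preserves $U$ and vanishes on $U^\perp$.

Take $I=\{s,t\}\subseteq J$ with $m_{st}<\infty$. Then the braid relation holds on $U$ by Lemma~\ref{lem:two}(i), and trivially on $U^\perp$. If $s\in J$, $t\notin J$ and $m_{st}$ is finite, then $m_{st}$ is even and both sides of the relation equal $X_s^{m_{st}/2}$. If $s,t\notin J$, both sides equal $1$. So $V$ is a Hecke module.

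\smallskip
\noindent{\sf The index.} For a spherical residue $R$ of type $I$, the space $F_R$ is the orthogonal sum of the spaces formed from $U$ and from $U^\perp$. The first has index $0$ by Lemma~\ref{lem:finite}. On the second the form is the pullback of the form of $U^\perp$ under $\sum c\otimes v_c\mapsto\sum v_c$, so its index is $\nu(U^\perp)=1$. Theorem~\ref{thm:index} now gives $\nu(F_\Delta)=1$.

\smallskip
\noindent{\sf Growth.} Put $n=|S|$ and $\Phi=1-L/n$. We have $1-Q_s=(1+q_sX_s)/(q_s+1)$. So by \eqref{eq:hecke} every power of $\Phi$ is a convex combination of the $X_w$. In case (A) we have $\la\eta,\Phi^k\eta\ra=-(1+\kappa/n)^k$. In case (B) we have $L\eta=-z$ and $Lz=0$, so that
$$\la\eta,\Phi^k\eta\ra=\Big\la\eta,\ \eta+\frac kn\,z\Big\ra=-1-\frac kn\sum_s|z_s|^2 .$$
In both cases the numbers $\la\eta,X_w\eta\ra$ must be unbounded.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:kernel}]
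The computation is the classical one for hyperbolic spaces \cite{FH}. Put $x_c=c\otimes\eta$, so that $[x_c,x_c]=-1$ and $\psi(c,d)=\log|[x_c,x_d]|$. Fix a chamber $o$. Since $\nu(F_\Delta)=1$, the form is positive semidefinite on $x_o^\perp$. So we can write $x_c=a_c(x_o+u_c)$ with $a_c\neq0$, $u_c\in x_o^\perp$ and $[u_c,u_c]<1$. Then $[x_c,x_d]=-a_c\overline{a_d}\,(1-[u_c,u_d])$, and
$$\psi(c,d)=\log|a_c|+\log|a_d|-\mathrm{Re}\sum_{k\geq1}\frac{[u_c,u_d]^k}{k}.$$
Each kernel $[u_c,u_d]^k$ is positive semidefinite by the Schur product theorem. Hence $\psi$ is of negative type. By Proposition~\ref{prop:lorentz} the function $\psi(o,\cdot)$ is unbounded.

Let $G$ act with open stabilizers and with orbit representatives $c_1,\dots,c_r$. Since
$$\sqrt{\psi(o,gc_i)}\leq\sqrt{\psi(o,go)}+\sqrt{\psi(o,c_i)},$$
the continuous function $g\mapsto\psi(o,go)$ of negative type is unbounded. This excludes property (T) \cite[\S\S2.10, 2.12]{BHV}.
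\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:haagerup}]
The first assertion is part of Theorem~\ref{thm:main}. Assume that $C$ is not positive definite. Its proper principal submatrices are positive definite, so we may use the module from the proof of Proposition~\ref{prop:lorentz} with $J=S$ and $C'=C$. We choose $\eta$ or $z$ with real coordinates. Case (A) occurs exactly if $\det C<0$.

Write $N(v)=-\la v,v\ra$. Since $\eta^\perp$ is positive semidefinite,
\begin{equation}\label{eq:rcs}
|\la v,\eta\ra|^2\geq N(v)\quad\text{for all }v\in V.
\end{equation}
A direct computation gives
\begin{equation}\label{eq:step}
N(X_sv)=N(v)+(1-q_s^{-2})\,|\la v,e_s\ra|^2 .
\end{equation}
Let $r$ exceed the length of every element of a proper standard parabolic subgroup. A reduced word of length $r$ then involves all of $S$. For $\ell(u)=r$ the quadratic form $D_u(v)=N(X_uv)-N(v)$ is positive semidefinite by \eqref{eq:step}. Suppose $D_u(v)=0$. As all $q_s\geq2$, each letter of $u$ in turn fixes $v$, and so $\la v,e_s\ra=0$ for all $s$.

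Put $y=\eta$ in case (A) and $y=z$ in case (B). Then $y$ lies in the span of the $e_s$, so $\la\,\cdot\,,y\ra$ vanishes wherever $D_u$ does. Since $V$ has finite dimension and there are finitely many $u$, there is $\epsilon>0$ with
$$N(X_uv)\geq N(v)+\epsilon\,|\la v,y\ra|^2\quad\text{for all $v$ and all $u$ of length }r .$$
Apply this to vectors $v=X_w\eta$. In case (A) we have $|\la v,y\ra|^2\geq N(v)$ by \eqref{eq:rcs}. In case (B) the vector $z$ is fixed by all $X_s$, so $\la v,y\ra=\la\eta,z\ra\neq0$. Cutting a reduced word into blocks of length $r$ shows that $N(X_w\eta)$ grows at least exponentially with $\ell(w)$ in case (A), and at least linearly in case (B).

By \eqref{eq:rcs} it follows that $\psi(c,d)\to\infty$ as $\ell(\delta(c,d))\to\infty$. So $g\mapsto\psi(o,go)$ is a proper function of negative type, and $G$ has the Haagerup property.

The real vectors of $F_\Delta$, taken modulo the radical and completed, form a Lorentzian space. The lines through the $x_c$ are points of the associated hyperbolic space, at distances $\mathrm{arcosh}\,|[x_c,x_d]|$. These distances are bounded for adjacent chambers, and in case (A) they grow at least linearly with $\ell(\delta(c,d))$. This is the required embedding.
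\end{proof}

\section{Examples}\label{sec:6}

If all $q_s$ equal $q$ and all labels are finite, then \eqref{eq:lambda} simplifies to
\begin{equation}\label{eq:equal}
C=1-\theta^{-1}B,\qquad\theta=\sqrt q+\frac1{\sqrt q},
\end{equation}
where $B$ has zero diagonal and $B_{st}=2\cos(\pi/m_{st})$.

\subsection{Triangle buildings}

Let $\Delta$ have rank three and finite labels, and let its three link graphs have spectral gaps $1-\lambda_i$. By Theorem~\ref{thm:main} a group acting geometrically on $\Delta$ has property (T) if and only if
\begin{equation}\label{eq:tri}
\lambda_1^2+\lambda_2^2+\lambda_3^2+2\lambda_1\lambda_2\lambda_3<1 .
\end{equation}
If $\Delta$ is thick and \eqref{eq:tri} fails, the group has the Haagerup property. No assumption is made on the generalized polygons which occur as links. The torus of \cite{BW} is a quotient of the thin building of type $(3,3,3)$, for which all $\lambda_i=\frac12$ and the left side of \eqref{eq:tri} equals $1$.

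For equal parameters put $k_i=4\cos^2(\pi/m_i)$. Then \eqref{eq:tri} reads
$$\theta\,(\theta^2-k_1-k_2-k_3)>2\sqrt{k_1k_2k_3}.$$
The table lists the least integer $q_0$ satisfying this for each hyperbolic type with labels in $\{2,3,4,6\}$. Property (T) holds for $q\geq q_0$ and the Haagerup property for $2\leq q<q_0$.
$$
\begin{array}{c|cccccc}
\text{type}&(2,4,6)&(2,6,6)&(3,3,4)&(3,3,6)&(3,4,4)&(3,4,6)\\ \hline
q_0&3&4&3&5&5&6
\end{array}
$$
$$
\begin{array}{c|ccccc}
\text{type}&(3,6,6)&(4,4,4)&(4,4,6)&(4,6,6)&(6,6,6)\\ \hline
q_0&7&6&8&9&10
\end{array}
$$

\subsection{Kac--Moody groups}

Let $(a_{st})$ be a generalized Cartan matrix of size $n\geq2$ with $a_{st}a_{ts}\leq3$ for $s\neq t$. Let $\Lambda$ be the associated simply connected split Kac--Moody group over $\FF_q$, with the discrete topology. It acts transitively on the chambers of two buildings $\Delta_\pm$ with all $q_s=q$, and $B_{st}=\sqrt{a_{st}a_{ts}}$ in \eqref{eq:equal}. Let $\rho_1\geq\rho_2\geq\cdots$ be the eigenvalues of $B$.

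\begin{cor}\label{cor:km}
Assume one of the following:
\begin{itemize}
\item[(a)] $\rho_2\leq\sqrt q+1/\sqrt q$,
\item[(b)] the diagram is simply laced with maximal degree $D\geq2$, and $q\geq4D-6$,
\item[(c)] no product $a_{st}a_{ts}$ equals $1$.
\end{itemize}
If $\rho_1\geq\sqrt q+1/\sqrt q$, then $\Lambda$ does not have property (T). If $\rho_1<\sqrt q+1/\sqrt q$ and $q\geq n$, then it does.

In particular, if the diagram is the simply laced complete graph on $n\geq4$ vertices, then $\Lambda$ has property (T) if and only if $q\geq n^2-2n-1$.
\end{cor}

\begin{proof}
In case (a) the matrix $C$ has at most one negative eigenvalue. In case (b) we use the theorem of Marcus, Spielman and Srivastava \cite{MSS} that a graph of maximal degree $D\geq2$ has a signed adjacency matrix with all eigenvalues at most $2\sqrt{D-1}$. Since $\theta^2>q+2\geq4(D-1)$, this gives a positive definite twist of $C$. In case (c) all labels are even.

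If $\rho_1\geq\theta$, then $C$ is not positive definite. Proposition~\ref{prop:kernel} applies to the action of $\Lambda$ on $\Delta_+$, with $J$ chosen as in the proof of Theorem~\ref{thm:main}(ii).

Let $\rho_1<\theta$. The closures $G_\pm$ of the images of $\Lambda$ in $\Aut(\Delta_\pm)$ are generated by compact panel stabilizers. So they are unimodular, and they have property (T) by Theorem~\ref{thm:main}(i). For $q\geq n$ the series $\sum_wq^{-\ell(w)}$ converges. By \cite{R,CG} the quotient of $\Lambda$ by a finite central subgroup is then a lattice in $G_+\times G_-$. Hence $\Lambda$ has property (T).

For the complete graph $\rho_1=n-1$ and $\rho_2=-1$. The inequality $(n-1)^2<q+2+1/q$ is equivalent to $q\geq n^2-2n-1$, which implies $q\geq n$.
\end{proof}

For instance, the group of the complete graph on four vertices has property (T) over $\FF_7$ but not over $\FF_5$. In general the sufficient condition $q>(n-1)^2$ of Ershov and Jaikin-Zapirain \cite{EJ} is within an additive constant of the truth.

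When every twist of $C$ has two or more negative eigenvalues, Theorem~\ref{thm:index} still computes the index of the reflection module on $\Delta$. The resulting action is on a symmetric space of higher rank, and we do not know how to extract a kernel of negative type from it. By Corollary~\ref{cor:coh} the remaining question concerns the Hecke algebra alone.

\begin{conj}\label{conj}
In every type, a group acting geometrically on $\Delta$ has property (T) only if $C$ is positive definite.
\end{conj}

\begin{thebibliography}{CCKW}

\bibitem[AB]{AB} P. Abramenko, K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem[As]{As} C. J. Ashcroft, \emph{Random groups do not have Property (T) at densities below $1/4$}, arXiv:2206.14616.

\bibitem[BW]{BW} E. Babson, V. Welker, \emph{Homological algebra and poset versions of the Garland method}, arXiv:2308.00972.

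\bibitem[BS]{BS} W. Ballmann, J. \'Swi\c{a}tkowski, \emph{On $L^2$-cohomology and property (T) for automorphism groups of polyhedral cell complexes}, Geom. Funct. Anal. 7 (1997).

\bibitem[BM1]{BM1} D. Barbasch, A. Moy, \emph{A unitarity criterion for $p$-adic groups}, Invent. Math. 98 (1989).

\bibitem[BM2]{BM2} D. Barbasch, A. Moy, \emph{Reduction to real infinitesimal character in affine Hecke algebras}, J. Amer. Math. Soc. 6 (1993).

\bibitem[BHV]{BHV} B. Bekka, P. de la Harpe, A. Valette, \emph{Kazhdan's Property (T)}, Cambridge Univ. Press, 2008.

\bibitem[BeS]{BeS} M. Bestvina, G. Savin, \emph{Bounded contractions for affine buildings}, Proc. Amer. Math. Soc. 148 (2020).

\bibitem[BoW]{BoW} A. Borel, N. Wallach, \emph{Continuous Cohomology, Discrete Subgroups, and Representations of Reductive Groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[BoS]{BoS} M. Bo\.zejko, R. Speicher, \emph{Completely positive maps on Coxeter groups, deformed commutation relations, and operator spaces}, Math. Ann. 300 (1994).

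\bibitem[BIM]{BIM} M. Burger, A. Iozzi, N. Monod, \emph{Equivariant embeddings of trees into hyperbolic spaces}, Int. Math. Res. Not. (2005).

\bibitem[CCKW]{CCKW} P.-E. Caprace, M. Conder, M. Kaluba, S. Witzel, \emph{Hyperbolic generalized triangle groups, property (T) and finite simple quotients}, J. London Math. Soc. (2022).

\bibitem[CG]{CG} L. Carbone, H. Garland, \emph{Existence of lattices in Kac--Moody groups over finite fields}, Commun. Contemp. Math. 5 (2003).

\bibitem[Ci]{Ci} D. Ciubotaru, \emph{Types and unitary representations of reductive $p$-adic groups}, Invent. Math. 213 (2018).

\bibitem[CIK]{CIK} C. W. Curtis, N. Iwahori, R. Kilmoyer, \emph{Hecke algebras and characters of parabolic type of finite groups with $(B,N)$-pairs}, Publ. Math. IH\'ES 40 (1971).

\bibitem[D]{D} M. W. Davis, \emph{The Geometry and Topology of Coxeter Groups}, Princeton Univ. Press, 2008.

\bibitem[DJ]{DJ} J. Dymara, T. Januszkiewicz, \emph{Cohomology of buildings and their automorphism groups}, Invent. Math. 150 (2002).

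\bibitem[EJ]{EJ} M. Ershov, A. Jaikin-Zapirain, \emph{Property (T) for noncommutative universal lattices}, Invent. Math. 179 (2010).

\bibitem[FH]{FH} J. Faraut, K. Harzallah, \emph{Distances hilbertiennes invariantes sur un espace homog\`ene}, Ann. Inst. Fourier 24 (1974).

\bibitem[Gar]{Gar} H. Garland, \emph{$p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups}, Ann. of Math. 97 (1973).

\bibitem[GP]{GP} M. Geck, G. Pfeiffer, \emph{Characters of Finite Coxeter Groups and Iwahori--Hecke Algebras}, Oxford Univ. Press, 2000.

\bibitem[GO]{GO} Z. Grinbaum-Reizes, I. Oppenheim, \emph{Curvature criterion for vanishing of group cohomology}, Groups Geom. Dyn. 16 (2022).

\bibitem[K]{K} M. Kassabov, \emph{Subspace arrangements and property T}, Groups Geom. Dyn. 5 (2011).

\bibitem[MSS]{MSS} A. W. Marcus, D. A. Spielman, N. Srivastava, \emph{Interlacing families I: Bipartite Ramanujan graphs of all degrees}, Ann. of Math. 182 (2015).

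\bibitem[MS]{MS} R. Meyer, M. Solleveld, \emph{Resolutions for representations of reductive $p$-adic groups via their buildings}, J. Reine Angew. Math. 647 (2010).

\bibitem[Op1]{Op1} I. Oppenheim, \emph{Property (T) for groups acting on affine buildings}, preprint, 2024.

\bibitem[Op2]{Op2} I. Oppenheim, \emph{The property (T) threshold for random groups and Banach fixed point properties}, arXiv:2609.21255.

\bibitem[R]{R} B. R\'emy, \emph{Construction de r\'eseaux en th\'eorie de Kac--Moody}, C. R. Acad. Sci. Paris 329 (1999).

\bibitem[Z]{Z} A. \.Zuk, \emph{Property (T) and Kazhdan constants for discrete groups}, Geom. Funct. Anal. 13 (2003).

\end{thebibliography}

\end{document}
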